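\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\cZ{\mathcal Z}
\newcommand\cW{\mathcal W}
\newcommand\eps{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\renewcommand\phi\varphi

\title[Centralizers near time-one maps of Anosov flows]{Centralizers near time-one maps of Anosov flows in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Damjanovi\'c, Wilkinson and Xu asked whether every conservative perturbation of the time-one map of a conservative Anosov flow has centralizer virtually $\Z$ or virtually $\R$. We show that the answer is yes for an open and dense set of Anosov flows on any manifold, and for the geodesic flow of every closed negatively curved manifold. No pinching and no invariant volume are needed. We also show that the answer is no for some mixing Anosov flows in dimension $5$. The starting point is a length-counting argument that Barthelm\'e and Gogolev used in dimension $3$.
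\end{abstract}

\maketitle

Damjanovi\'c, Wilkinson and Xu \cite{DWX} discovered that a volume-preserving perturbation of the time-one map of a geodesic flow in negative curvature either has virtually trivial centralizer or belongs to a smooth flow. Their theorem requires the geodesic flow to be $2$-bunched or to have narrow band spectrum. They asked whether it holds for an arbitrary volume-preserving Anosov flow \cite[Question 1]{DWX}. Barthelm\'e and Gogolev \cite{BG} dealt with $3$-manifolds, and Wang \cite{Wang} later removed the invariant volume from both results.

There are two obstacles in higher dimension. The smoothness of the flow is obtained from bunching or from normal forms, and both restrict the spectrum. The finiteness of the action of the centralizer on the space of center leaves is obtained from the topology of the manifold, about which very little is known for a general Anosov flow. In this paper we remove both obstacles and answer the question.

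Throughout, $M$ is a closed connected manifold, diffeomorphisms are $C^\infty$, and so are flows unless we say otherwise. We write $\cZ(f)$ for the centralizer of $f$ in $\mathrm{Diff}^\infty(M)$. We say that $f$ \emph{satisfies the dichotomy} if one of the following holds:
\begin{itemize}
\item $\{f^n\mid n\in\Z\}$ has finite index in $\cZ(f)$;
\item $f=\psi^1$ for an Anosov flow $\psi^t$ which preserves every smooth volume preserved by $f$, and $\{\psi^t\mid t\in\R\}$ has finite index in $\cZ(f)$.
\end{itemize}

A partially hyperbolic diffeomorphism $f$ with one-dimensional center is a \emph{discretized Anosov flow} if $f(x)=c^{\tau(x)}(x)$, where $c^t$ is a topological Anosov flow tangent to the center bundle and $\tau$ is continuous and positive. Every $C^1$-small perturbation of the time-one map of an Anosov flow is of this kind \cite{HPS,Mar}. Let $\cZ^c(f)$ be the group of those $g\in\cZ(f)$ that can be written as $g(x)=c^{\sigma_g(x)}(x)$ with $\sigma_g\colon M\to\R$ continuous. Recall that $f$ is \emph{accessible} if any two points are joined by an $su$-path, that is, a path made of finitely many legs in stable and unstable leaves.

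\begin{thmintro}\label{thm_center}
Let $f$ be an accessible discretized Anosov flow, in any dimension. Then one of the following holds.
\begin{enumerate}
\item $\cZ^c(f)$ is infinite cyclic, and $\cZ(f)$ is discrete in the $C^0$ topology.
\item $f=\psi^1$ for a $C^\infty$ Anosov flow $\psi^t$, and $\cZ^c(f)=\{\psi^t\mid t\in\R\}$. This flow preserves every smooth volume preserved by $f$.
\end{enumerate}
\end{thmintro}

By bounding the index of $\cZ^c(f)$ in $\cZ(f)$, we obtain the positive part of the answer.

\begin{thmintro}\label{thm_generic}
There is a $C^1$-open and $C^\infty$-dense subset of the Anosov vector fields on $M$ whose flows $\phi^t$ have the following property: every diffeomorphism sufficiently $C^1$-close to $\phi^1$ satisfies the dichotomy. The same is true among the Anosov vector fields that preserve a given smooth volume.
\end{thmintro}

\begin{thmintro}\label{thm_geodesic}
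Let $\phi^t$ be the geodesic flow of any closed negatively curved manifold, and let $t_0\neq0$. Every diffeomorphism sufficiently $C^1$-close to $\phi^{t_0}$ satisfies the dichotomy.
\end{thmintro}

Constant roof suspensions are obvious exceptions to the dichotomy, so the question is really about mixing flows. There are exceptions among these too.

\begin{thmintro}\label{thm_example}
For each $m\geq1$ there is a mixing volume-preserving Anosov flow $\phi^t$ in dimension $2m+3$ with the following property. The map $\phi^1$ is a $C^\infty$ limit of accessible volume-preserving diffeomorphisms which embed in no flow and whose centralizers contain $\Z^2\times\mathrm{SL}(m,\Z)$.
\end{thmintro}

\begin{rem}
In Theorem \ref{thm_generic} the flow is generic, but the perturbation is arbitrary. This is what separates it from the generic triviality theorems of Burslem \cite{Bur} and of Bakker, Fisher and Hasselblatt \cite{BFH}. The flow need not be transitive. We prove the conclusion under an explicit nondegeneracy condition on the temporal distance, and under this condition it holds for $\phi^{t_0}$ for every $t_0\neq0$. Other nondegeneracy conditions of a related kind have been used for conjugacy problems in \cite{GRH,Gog}.
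\end{rem}

\begin{rem}
By \cite{BPW}, Theorem \ref{thm_center} applies near the time-one map of every volume-preserving Anosov flow whose strong foliations are not jointly integrable. So for all these flows a perturbation either has \emph{discrete} centralizer or belongs to a smooth flow. We do not characterize the flows for which the full dichotomy fails. For instance, we do not know whether a contact flow can be among them.
\end{rem}

The idea that we take from \cite[Lemma 1.3]{BG}, which goes back to \cite{DWX}, is that a symmetry of $f$ preserves the length of center arcs, provided that length is counted in fundamental domains of $f$. In those papers this is applied to closed center leaves, in order to control a mapping class. To prove Theorem \ref{thm_generic} we apply it instead to the center gaps of $su$-quadrilaterals. This makes the whole centralizer equicontinuous modulo $f$, down to a small fixed scale, and the topology of $M$ plays no role. The new ingredient of Theorem \ref{thm_center} is an a priori estimate, Lemma \ref{lem_apriori}, which takes the place of normal forms.

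\section{Proof of Theorem \ref{thm_center}}

Let $f$ be a discretized Anosov flow. We use a smooth metric for which $Df$ contracts $E^s$ and $Df^{-1}$ contracts $E^u$, and we give $c^t$ unit speed. By \cite{Mar}, $f$ is dynamically coherent: besides the strong foliations $\cW^s$, $\cW^u$, it preserves foliations $\cW^{cs}$, $\cW^{cu}$ which intersect along the orbit foliation $\cW^c$ of $c^t$. We write $\cW^*_r(x)$ for the closed leafwise ball of radius $r$. Every element of $\cZ(f)$ preserves the partially hyperbolic splitting, and hence $\cW^s$ and $\cW^u$.

Coherence gives a \emph{local product structure}. There are $K\geq1$ and $\eps_0>0$ such that any $x,y$ with $d(x,y)\leq\eps_0$ are joined by a path with one stable, one unstable and one center leg, in any prescribed order, each of length at most $Kd(x,y)$. Once the order is fixed, the corners are unique among such paths with legs of length at most $2K\eps_0$.

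The flow $c^t$ has countably many closed orbits, so the non-closed ones are dense. Hence $g\in\cZ^c(f)$ determines $\sigma_g$, and $\sigma_{gh}=\sigma_h+\sigma_g\circ h$.

Let $L_x$ be a copy of $\R$, viewed as the universal cover of $\cW^c(x)$ through $t\mapsto c^t(x)$. A change of base point along the leaf is a translation. We use two kinds of lifts.
\begin{itemize}
\item A diffeomorphism $k$ that preserves $\cW^c$ lifts to a homeomorphism $k_*\colon L_x\to L_{kx}$ with $k_*(0)=0$. It depends continuously on $x$.
\item The group $\cZ^c(f)$ acts on each $L_x$ by the increasing homeomorphisms $\hat g(t)=t+\sigma_g(c^tx)$.
\end{itemize}
Suppose that $k$ preserves $\cW^c$ and commutes with $g\in\cZ^c(f)$. The uniqueness of $\sigma_g$ gives $k_*(\sigma_g(x))=\sigma_g(kx)$ for all $x$, that is,
\begin{equation}\label{eq_intertwine}
k_*\circ\hat g=\hat g\circ k_*.
\end{equation}
The case $g=f$ is the observation from \cite{BG} mentioned above. It says that $k_*(\hat f^n(0))=\hat f^n(0)$ for all $n$, where the two sides are computed from $L_x$ and in $L_{kx}$ respectively. So $k_*$ is increasing, and
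\begin{equation}\label{eq_length}
|k_*(t)|\leq\Big(\frac{|t|}{\min\tau}+1\Big)\max\tau ,
\end{equation}
a bound which does not depend on $k$.

\begin{lemma}\label{lem_expansive}
There is $\eta_0>0$ such that every $g\in\cZ(f)$ with $d_{C^0}(g,\mathrm{Id})\leq\eta_0$ belongs to $\cZ^c(f)$ and satisfies $|\sigma_g|\leq Kd_{C^0}(g,\mathrm{Id})$. The constant $\eta_0$ depends only on $\eps_0$ and on a Lipschitz constant for $f^{\pm1}$.
\end{lemma}

\begin{proof}
We have $d(f^nx,f^ngx)\leq\eta_0$ for all $n\in\Z$. By uniqueness and induction, $f^n$ sends the short three-legged path from $x$ to $gx$ to the one from $f^nx$ to $f^ngx$. So its stable and unstable legs stay short under all iterates, and must be trivial. The signed length of the center leg is the function $\sigma_g$.
\end{proof}

\begin{lemma}\label{lem_holonomy}
Let $y\in\cW^s(x)$. There is a unique continuous map $H=H_{x,y}\colon L_x\to L_y$ with $H(0)=0$ such that $c^tx$ and $c^{H(t)}y$ lie on the same stable leaf, at a leafwise distance that is locally bounded in $t$. It is an increasing homeomorphism. Moreover,
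\[
k_*\circ H_{x,y}=H_{kx,ky}\circ k_*\qquad\text{and}\qquad H_{x,y}\circ\hat g=\hat g\circ H_{x,y}
\]
for every $k\in\cZ(f)$ that preserves $\cW^c$ and every $g\in\cZ^c(f)$. The same holds for unstable leaves.
\end{lemma}

\begin{proof}
Suppose that two such maps $H,H'$ agree at $t_0$. Take $n$ large, and then $t$ close to $t_0$. The images under $f^n$ of $c^{H(t)}y$ and $c^{H'(t)}y$ lie in one local stable leaf, and the image of the center arc between them is short. A short center arc meets a local stable leaf at most once, so $H(t)=H'(t)$. Thus $\{H=H'\}$ is open and closed. This proves uniqueness, on any interval containing $0$.

Fix $T>0$. If $y$ is close enough to $x$ in $\cW^s(x)$, the stable holonomy inside $\cW^{cs}(x)$ defines $H$ on $[-T,T]$. There it is strictly increasing, and as close to the identity as we wish. For general $y$, the intervals $f^n_*[-T,T]$ are bounded independently of $n$ by \eqref{eq_length}. So for large $n$ we can define $H$ on $[-T,T]$ by
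\begin{equation}\label{eq_holonomy}
H_{x,y}=(f_*^n)^{-1}\circ H_{f^nx,f^ny}\circ f^n_* .
\end{equation}
This proves existence. The first identity follows from uniqueness.

For the second identity, after a change of base point we must show that $H_{x,y}(\sigma_g(x))=\sigma_g(y)$. By \eqref{eq_intertwine} and \eqref{eq_holonomy} we may assume that $y$ is very close to $x$ in $\cW^s(x)$. Then both numbers are close to $\sigma_g(x)$, and both correspond to points in the local stable leaf of $gx$. So they are equal. Finally, $H$ is onto because it commutes with $\hat f$.
\end{proof}

For the rest of this section $f$ is accessible. The next lemma follows a known line of argument; compare \cite{AVW,DWX,Wang}.

\begin{lemma}\label{lem_flow}
Either $\cZ^c(f)$ is infinite cyclic, with a generator $g$ such that $\sigma_g>0$, or there is a continuous flow $\psi^t(x)=c^{\sigma_t(x)}(x)$ with the following properties:
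\begin{enumerate}
\item $\psi^1=f$, and $\cZ^c(f)=\{\psi^t\mid t\in G\}$ for a dense subgroup $G$ of $\R$;
\item $t\mapsto\sigma_t$ is continuous from $\R$ to $C^0(M)$, and $\sigma_t=\sigma_{\psi^t}$ for $t\in G$;
\item for each $x$, the map $t\mapsto\sigma_t(x)$ is an increasing homeomorphism of $\R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given $x,y\in M$, compose holonomies along an $su$-path from $x$ to $y$. We get an increasing homeomorphism $H$ of $\R$, fixing $0$, such that
\begin{equation}\label{eq_sigma}
\sigma_g(y)=H(\sigma_g(x))\qquad\text{for all } g\in\cZ^c(f).
\end{equation}
So $\sigma_g$ vanishes everywhere or nowhere, and $\cZ^c(f)$ acts freely on $L_x$. By H\"older's theorem there is an injective homomorphism $\rho\colon\cZ^c(f)\to\R$ with $\rho(f)=1$, such that $\rho(g)>0$ if and only if $\sigma_g>0$. Since
\begin{equation}\label{eq_difference}
\sigma_g-\sigma_h=\sigma_{gh^{-1}}\circ h,
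\end{equation}
the function $\sigma_g$ increases strictly with $\rho(g)$. If the image $G$ of $\rho$ is discrete, we are in the first case. Assume that it is dense.

Let $e(x)=\inf\{\sigma_g(x)\mid\rho(g)>0\}$. Fix $x$ and put $t=e(x)$. If $0<\rho(h)<\rho(g)$, then $t\leq\hat h^{-1}\hat g(0)$ in $L_x$, so $\hat h(t)\leq\sigma_g(x)$. Taking infima gives $e(c^tx)=0$. By \eqref{eq_sigma}, $e$ then vanishes everywhere. By Dini's theorem, $\sigma_g\to0$ uniformly as $\rho(g)\to0$. So by \eqref{eq_difference} the map $\rho(g)\mapsto\sigma_g$ is uniformly continuous from $G$ to $C^0(M)$, and it extends to $\R$. The flow property passes to the limit. The map $t\mapsto\sigma_t(x)$ is strictly increasing because $G$ is dense, and it is onto because $\sigma_1=\tau>0$.
\end{proof}

So far $\psi^t$ is only known to be smooth for $t\in G$. The following estimate allows us to pass to the limit. It uses the classical fact that the commutation relation contracts derivatives of high order (see for instance \cite{dlL}), together with a rescaling argument in the manner of Brody.

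\begin{lemma}\label{lem_apriori}
Let $\mathcal G\subset\cZ(f)$ be an equicontinuous family. For each $k$, the derivatives of order $k$ of the elements of $\mathcal G$ along $\cW^s$ and along $\cW^u$ are uniformly bounded.
\end{lemma}

\begin{proof}
We treat $\cW^s$. Embed $M$ isometrically in a Euclidean space. The stable leaves are complete and uniformly $C^\infty$. We give them the induced metric and its Levi-Civita connection. For $g\in\cZ(f)$, viewed as a map between stable leaves, let $\nabla^jg=\nabla^{j-1}(Dg|_{E^s})$ and
\[
M_j=M_j(g)=\sup_{x\in M}\|\nabla^jg(x)\|,
\]
where the norm is that of multilinear maps. These numbers are finite because $g$ is smooth.

Let $\lambda=\sup\|Df|_{E^s}\|<1$ and $\mu=\inf\|(Df|_{E^s})^{-1}\|^{-1}>0$. It is enough to bound $M_1,\dots,M_k$ for each $k\geq2$ such that $\lambda^k<\mu$. Differentiate $f\circ g=g\circ f$ covariantly $k$ times. On the left we get $Df\cdot\nabla^kg$, plus terms $\nabla^lf(\nabla^{j_1}g,\dots,\nabla^{j_l}g)$ with $l\geq2$ and $j_1+\dots+j_l=k$. On the right we get $\nabla^kg(Df,\dots,Df)$, plus terms linear in some $\nabla^lg$ with $l<k$. Therefore
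\begin{equation}\label{eq_top}
(\mu-\lambda^k)M_k\leq C\sum_{\substack{l\geq2,\ j_i\geq1\\ j_1+\dots+j_l=k}}M_{j_1}\cdots M_{j_l}+C\sum_{l=1}^{k-1}M_l,
\end{equation}
where $C$ depends only on $f$ and $k$.

Suppose that $R=\max_{1\leq j\leq k}M_j^{1/j}$ tends to infinity along a sequence in $\mathcal G$. We show that $M_j=o(R^j)$ for all $j\leq k$, which is absurd.

Let $\gamma$ be a unit speed geodesic of a stable leaf, and put $\xi(s)=g(\gamma(s/R))$. The second fundamental forms of the leaves are bounded, and $M_1\leq R$, $M_2\leq R^2$. So the Euclidean acceleration of $\xi$ is bounded by a uniform constant $C'$. For every $s>0$,
\[
|\xi'(0)|\leq\frac{|\xi(s)-\xi(0)|}{s}+\frac{C's}{2}.
\]
For fixed $s$ the first term tends to $0$, uniformly in $\gamma$, by equicontinuity. As $s$ is arbitrary and $\sup_\gamma|\xi'(0)|=M_1/R$, we get $M_1=o(R)$.

Now let $2\leq j<k$. Apply Taylor's formula to $\nabla^{j-1}g$ along leafwise geodesics, in parallel frames. This gives $M_j\leq2M_{j-1}/r+rM_{j+1}/2$ for all $r>0$, so $M_j\leq2(M_{j-1}M_{j+1})^{1/2}$. Since $M_{j+1}\leq R^{j+1}$, induction gives $M_j=o(R^j)$ for all $j<k$. The right-hand side of \eqref{eq_top} is then $o(R^k)$, so $M_k=o(R^k)$ as well.
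\end{proof}

\begin{lemma}\label{lem_smooth}
In the second case of Lemma \ref{lem_flow}, each $\psi^t$ is a $C^\infty$ diffeomorphism.
\end{lemma}

\begin{proof}
The map $\psi^t$ is a uniform limit of elements of $\cZ(f)$. By Lemma \ref{lem_apriori} and the Arzel\`a--Ascoli theorem, it is uniformly $C^\infty$ along $\cW^s$ and $\cW^u$. It remains to treat the center direction.

Let $\delta>0$, and let $I_x$ be the center arc of length $\sigma_\delta(x)$ from $x$ to $\psi^\delta(x)$. Then $f^n(I_x)=I_{f^nx}$, whose length lies between $\min\sigma_\delta>0$ and $\max\sigma_\delta$. Let $\omega(\delta)$ be the largest oscillation of $\log\|Df|_{E^c}\|$ on such arcs, so that $\omega(\delta)\to0$ as $\delta\to0$. By the mean value theorem,
\[
\big|\log\|Df^n|_{E^c(x)}\|\,\big|\leq n\,\omega(\delta)+\log\frac{\max\sigma_\delta}{\min\sigma_\delta}\qquad(n\geq0).
\]
So the center derivative is uniformly subexponential. Thus $f$ is $r$-normally hyperbolic and center $r$-bunched for every $r$. In this situation the leaves of $\cW^c$, $\cW^{cs}$ and $\cW^{cu}$ are uniformly $C^\infty$, and so are the local stable and unstable holonomies between center leaves (\cite{HPS,PSW}; see also \cite[Section 2]{Wang}). By \eqref{eq_holonomy}, each $H_{x,y}$ is $C^\infty$. Its derivatives on $[-T,T]$ are bounded in terms of $T$ and of the leafwise distance from $x$ to $y$.

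Fix $x_0\in M$. The lifts $\hat\psi^t(s)=s+\sigma_t(c^sx)$ commute with all holonomies, by continuity, and they act simply transitively on each $L_x$. Take an $su$-path from $x_0$ to $c^{\sigma_t(x_0)}(x_0)$. Its holonomy, followed by a change of base point, is a $C^\infty$ diffeomorphism of $L_{x_0}$. It sends $0$ to $\sigma_t(x_0)$ and commutes with the flow $\hat\psi$, so it equals $\hat\psi^t$. Hence $\hat\psi^t$ is smooth on $L_{x_0}$.

The set of points reached from $x_0$ by $su$-paths with at most $n$ legs of length at most $1$ is compact. By Baire's theorem it has nonempty interior $U$ for some $n$. Every point is joined to $U$ by an $su$-path, and nearby points are joined to $U$ by nearby paths. By compactness, every $y$ is joined to $x_0$ by an $su$-path with a bounded number of legs of bounded length. If $H$ is the holonomy of this path, then $\hat\psi^t|_{L_y}=H\circ\hat\psi^t|_{L_{x_0}}\circ H^{-1}$. So $\psi^t$ is uniformly $C^\infty$ along $\cW^c$.

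Journ\'e's lemma \cite{Jou} says that a function is $C^\infty$, with uniform bounds, if it is uniformly $C^\infty$ along two transverse continuous foliations with uniformly $C^\infty$ leaves. We apply it to $\cW^c$ and $\cW^s$ inside the leaves of $\cW^{cs}$, and then to $\cW^{cs}$ and $\cW^u$. So $\psi^t$ is $C^\infty$, and so is its inverse $\psi^{-t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_center}]
In the first case of Lemma \ref{lem_flow}, the functions $|\sigma_g|$ with $g\neq\mathrm{Id}$ have a common positive lower bound. So $\cZ(f)$ is discrete by Lemma \ref{lem_expansive}.

In the second case, Lemma \ref{lem_smooth} gives $\cZ^c(f)=\{\psi^t\mid t\in\R\}$. A continuous action of a Lie group by $C^\infty$ diffeomorphisms is a $C^\infty$ action \cite[Chapter V]{MZ}, so $\psi^t$ is a smooth flow. It has no stationary point, so its generator spans $E^c$. It preserves the splitting and $\psi^1=f$, so it is Anosov.

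Suppose that $f$ preserves a smooth volume. The Jacobian of $\psi^t$ with respect to this volume is continuous and $f$-invariant, so it is constant on stable and unstable leaves. By accessibility it is constant, and hence equal to $1$.
\end{proof}

\section{Proof of Theorem \ref{thm_generic}}

Let $\phi^t$ be an Anosov flow. We use an adapted metric in which it has unit speed. The phrase ``for $f$ near $\phi^1$'' means: for all $f$ in some $C^1$-neighborhood of $\phi^1$, which may depend on the constants chosen before.

We use the following facts from \cite{HPS,Mar}. For $f$ near $\phi^1$, the map $f$ is a discretized Anosov flow, and $c^t$ is orbit equivalent to $\phi^t$. The bundle $E^c$ is uniquely integrable, so every element of $\cZ(f)$ preserves $\cW^c$. The constants $K$, $\eps_0$ and $\eta_0$ can be chosen independently of $f$. As $f\to\phi^1$, the local strong leaves of $f$ converge to those of $\phi^t$, the flow $c^t$ converges to $\phi^t$, and $\tau\to1$. It follows that $f_*\to\mathrm{Id}$. By \eqref{eq_holonomy}, the holonomies along legs of bounded length also tend to the identity, uniformly on compact intervals.

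Fix $0<\eps\leq\eps_0/2$. Let $x\in\cW^s_\eps(p)$ and $y\in\cW^u_\eps(p)$. The local product structure joins $x$ to $y$ by an unstable leg from $x$ to a point $z$, a center leg from $z$ to $w=c^\Delta(z)$, and a stable leg from $w$ to $y$. We call this figure the \emph{quadrilateral} of $(p,x,y)$. Its holonomy is
\[
Q_{p,x,y}=H_{y,p}\circ H_{w,y}\circ S\circ H_{x,z}\circ H_{p,x}\colon L_p\to L_p,
\]
where $S(t)=t-\Delta$ is the change of base point from $z$ to $w$. It is an increasing homeomorphism commuting with $\hat f$. We measure the gap of the quadrilateral in fundamental domains of $f$, by the translation number
\[
\theta_f(p,x,y)=\lim_{n\to\infty}\frac{k_n}{n},\qquad\text{where}\quad \hat f^{k_n}(0)\leq Q_{p,x,y}^n(0)<\hat f^{k_n+1}(0).
\]
As usual, $|\theta_f-k_n/n|\leq1/n$.

For $f=\phi^1$, the number $\Delta=\Delta_\phi(p,x,y)$ is the \emph{temporal distance}, and $Q_{p,x,y}$ is the translation by $-\Delta_\phi$. Hence, if $f_n\to\phi^1$ and triples $(p_n,x_n,y_n)$ for $f_n$ converge to $(p,x,y)$, then
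\begin{equation}\label{eq_limit}
Q_{p_n,x_n,y_n}(t)\to t-\Delta_\phi(p,x,y)\ \text{ locally uniformly},\qquad\theta_{f_n}(p_n,x_n,y_n)\to-\Delta_\phi(p,x,y).
\end{equation}

Call $\phi^t$ \emph{degenerate} if there are a point $p$ and compact connected sets $A\subset\cW^s_\eps(p)$ and $B\subset\cW^u_\eps(p)$, each containing $p$ and not reduced to $p$, such that $\Delta_\phi(p,\cdot,\cdot)$ vanishes on $A\times B$. A nontrivial continuum contains arbitrarily small nontrivial subcontinua through each of its points. So this notion does not depend on $\eps$ or on the metric. It is also unchanged by a linear rescaling of time.

We will show that the dichotomy holds near the time-one map of every nondegenerate flow, and then that nondegenerate flows are dense. We begin with a uniform version of Brin's quadrilateral argument. Its hypothesis holds for nondegenerate flows.

\begin{lemma}\label{lem_access}
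Suppose that for all $p\in M$ and $r\in(0,\eps]$, the function $\Delta_\phi(p,\cdot,\cdot)$ is not identically zero on $\cW^s_r(p)\times\cW^u_r(p)$.
\begin{enumerate}
\item For each $r\in(0,\eps]$ there is $\kappa>0$ with the following property. For $f$ near $\phi^1$ and every $p$, there are $x\in\cW^s_r(p)$ and $y\in\cW^u_r(p)$ such that the interval with endpoints $Q_{p,x,y}^{\pm1}(0)$ contains $[-\kappa,\kappa]$.
\item There is $N$ such that, for $f$ near $\phi^1$, any two points are joined by an $su$-path with at most $N$ legs, each of length at most $\eps$. In particular $f$ is accessible.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part follows from \eqref{eq_limit} and the compactness of $M$. Apply it with $r=\eps$, and slide $x$ to $p$. This deforms $Q_{p,x,y}$ continuously to the identity. So every $t\in[-\kappa,\kappa]$ equals $Q(0)$ or $Q^{-1}(0)$ for the holonomy $Q$ of some quadrilateral at $p$. Thus $p$ is joined to $c^t(p)$ by an $su$-path with four legs of uniformly bounded length. By the local product structure, any two points at distance at most $\min(\eps_0,\kappa/K)$ are joined by six such legs. The second part follows by subdividing the legs, since $M$ is compact and connected.
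\end{proof}

By a \emph{stable path} we mean a nonconstant path in a stable leaf of $f$, and likewise for unstable paths.

\begin{lemma}\label{lem_invariance}
Let $f$ be near $\phi^1$ and $g\in\cZ(f)$. Let $\alpha\colon[0,1]\to\cW^s_\eps(p)$ and $\beta\colon[0,1]\to\cW^u_\eps(p)$ be paths starting at $p$, such that $g\alpha$ lies in $\cW^s_\eps(gp)$ and $g\beta$ lies in $\cW^u_\eps(gp)$. Then, for all $x$ on $\alpha$ and $y$ on $\beta$,
\[
g_*\circ Q_{p,x,y}=Q_{gp,gx,gy}\circ g_*\qquad\text{and}\qquad\theta_f(gp,gx,gy)=\theta_f(p,x,y).
\]
\end{lemma}

\begin{proof}
The map $g$ sends the three-legged path from $\alpha(s)$ to $\beta(t)$ to a path of the same type from $g\alpha(s)$ to $g\beta(t)$. Measure its strong legs by the leafwise distance between their endpoints, and let $\ell(s,t)$ be the length of its longest leg. Then $\ell$ is continuous and $\ell(0,0)=0$. By uniqueness in the local product structure, $\ell\leq3K\eps$ implies $\ell\leq2K\eps$. So $\ell\leq2K\eps$ everywhere, and $g$ sends the quadrilateral of $(p,x,y)$ to that of $(gp,gx,gy)$. The first identity now follows from Lemma \ref{lem_holonomy}. The second follows from the first and from $g_*\circ\hat f=\hat f\circ g_*$.
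\end{proof}

Write $|\alpha|$ for the leafwise diameter of the image of a path. We attach integer sizes to a stable path $\alpha$ and to an unstable path $\beta$:
\[
a(\alpha)=\max\{n\in\Z\mid|f^n\alpha|\geq\eps\},\qquad b(\beta)=\max\{n\in\Z\mid|f^{-n}\beta|\geq\eps\}.
\]
Then $a(f\alpha)=a(\alpha)-1$ and $b(f\beta)=b(\beta)+1$, so the sum $a(\alpha)+b(\beta)$ is invariant under $f$. Through each point there are paths of every size. There are constants $\lambda<1<\Lambda$, independent of $f$ near $\phi^1$, such that for $m\geq0$
\begin{equation}\label{eq_size}
a(\alpha)\geq-m\ \Rightarrow\ |\alpha|\geq\Lambda^{-m}\eps,\qquad a(\alpha)<-m\ \Rightarrow\ |\alpha|<\lambda^m\eps,
\end{equation}
and the same holds for $b$.

The next lemma says that a symmetry cannot shrink a stable path and an unstable path through the same point by a large factor at the same time.

\begin{lemma}\label{lem_collapse}
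Suppose that $\phi^t$ is nondegenerate. For each integer $D\geq0$ there is an integer $D'\geq0$ with the following property. For $f$ near $\phi^1$, every $g\in\cZ(f)$, and every stable path $\alpha$ and unstable path $\beta$ that meet,
\[
a(\alpha)+b(\beta)\geq-D\quad\Longrightarrow\quad a(g\alpha)+b(g\beta)\geq-D'.
\]
\end{lemma}

\begin{proof}
Let $r=\Lambda^{-D}\eps/2$. We claim that there is $\kappa>0$ such that the following holds for $f$ near $\phi^1$. If $\alpha'\subset\cW^s_r(p)$ and $\beta'\subset\cW^u_r(p)$ are paths from $p$ to the boundaries of these balls, then $|\theta_f(p,x,y)|\geq\kappa$ for some $x$ on $\alpha'$ and $y$ on $\beta'$. Otherwise, take counterexamples with $f_n\to\phi^1$ and $\kappa=1/n$. Along a subsequence, the base points converge to some $p$, and the paths converge in the Hausdorff topology to continua $A$ and $B$ in the local strong leaves of $\phi^t$ through $p$. Each contains $p$ and a point at leafwise distance $r$ from $p$. By \eqref{eq_limit}, $\Delta_\phi(p,\cdot,\cdot)$ vanishes on $A\times B$. This contradicts nondegeneracy and proves the claim.

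By \eqref{eq_limit} again, there is $m\geq0$ such that, for $f$ near $\phi^1$, we have $|\theta_f(p,x,y)|<\kappa$ whenever $x$ and $y$ are within leafwise distance $\lambda^m\eps$ of $p$. Put $D'=2m+1$.

Suppose that the implication fails for $g,\alpha,\beta$, and let $p$ be a common point of the two paths. Applying a power of $f$ to both paths, we may assume that $a(\alpha)=0$ and $b(\beta)\geq-D$. Both then have diameter at least $2r$, so they contain paths $\alpha',\beta'$ as in the claim. Composing $g$ with a power of $f$, we may also assume that $a(g\alpha)=-m-1$, and hence $b(g\beta)<-m$. Then $g\alpha$ and $g\beta$ have diameter less than $\lambda^m\eps$. By Lemma \ref{lem_invariance}, $|\theta_f(p,\cdot,\cdot)|<\kappa$ on $\alpha'\times\beta'$, contrary to the claim.
\end{proof}

\begin{lemma}\label{lem_equicontinuous}
Suppose that $\phi^t$ is nondegenerate. For each $\eta>0$ there is $\delta>0$ with the following property. For $f$ near $\phi^1$ and every $g\in\cZ(f)$, there is $n\in\Z$ such that $h=f^ng$ satisfies
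\[
d(x,y)\leq\delta\quad\Longrightarrow\quad d(hx,hy)\leq\eta .
\]
\end{lemma}

\begin{proof}
All constants in this proof are independent of $f$ and $g$.

\emph{Step 1: comparing scales at one point.} Let $C$ be the constant given by Lemma \ref{lem_collapse} for $D=0$, and let $J-1$ be the one for $D=C$. We apply that lemma to $g$ and to $g^{-1}$. For paths $\alpha$ and $\beta$ that meet, we obtain
\begin{align}
a(\alpha)+b(\beta)\geq0\ &\Longrightarrow\ a(g\alpha)+b(g\beta)\geq-C,\label{eq_big}\\
a(\alpha)+b(\beta)\leq-J\ &\Longrightarrow\ a(g\alpha)+b(g\beta)<-C.\label{eq_small}
\end{align}
Let $\alpha,\alpha'$ be stable paths through a point $p$, with $a(\alpha)\leq a(\alpha')-J$. Choose $\beta$ through $p$ with $b(\beta)=-a(\alpha')$. Then \eqref{eq_big} applies to $(\alpha',\beta)$ and \eqref{eq_small} applies to $(\alpha,\beta)$. So $a(g\alpha)<a(g\alpha')$. Inserting paths of intermediate sizes through $p$, we get, for all $j\geq1$,
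\begin{equation}\label{eq_decay}
a(\alpha)\leq a(\alpha')-jJ\quad\Longrightarrow\quad a(g\alpha)\leq a(g\alpha')-j.
\end{equation}
This holds for every $g\in\cZ(f)$, and it holds in the same way for unstable paths.

\emph{Step 2: comparing different points.} Call a path of size $0$ a \emph{unit path}. For unit stable and unstable paths put $\nu(\alpha)=a(g\alpha)$ and $\nu(\beta)=-b(g\beta)$. We claim that the values of $\nu$ on two unit paths that meet differ by at most $C_1=C+J(J+1)$.

If the paths have the same type, the values differ by less than $J$, by \eqref{eq_decay} for $g^{-1}$. Suppose that $\alpha$ is stable and $\beta$ is unstable. Then $\nu(\alpha)-\nu(\beta)\geq-C$ by \eqref{eq_big}. Choose a stable path $\alpha''$ of size $-J$ through their common point. By \eqref{eq_small}, $a(g\alpha'')+b(g\beta)<0$. By \eqref{eq_decay} for $g^{-1}$, with $j=J+1$, we have $a(g\alpha)<a(g\alpha'')+J(J+1)$. So $\nu(\alpha)-\nu(\beta)<J(J+1)$, and the claim follows.

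A leg of length at most $\eps$ extends to a path of diameter exactly $\eps$, which is a unit path. So by Lemma \ref{lem_access}(2), the values of $\nu$ on any two unit paths differ by at most $C_2=(N+1)C_1$. Replacing $g$ by $f^ng$ subtracts $n$ from all these values. We choose $h=f^ng$ so that they all lie in $[-C_2,C_2]$.

By \eqref{eq_decay}, $h$ sends every stable or unstable path of size at most $-jJ$ to a path of size at most $C_2-j$. In view of \eqref{eq_size}, for each $\eta'>0$ there is therefore $r\in(0,\eps]$ such that
\begin{equation}\label{eq_leafwise}
h(\cW^s_r(p))\subset\cW^s_{\eta'}(hp)\quad\text{and}\quad h(\cW^u_r(p))\subset\cW^u_{\eta'}(hp)\qquad\text{for all }p\in M.
\end{equation}

\emph{Step 3: the center direction.} By \eqref{eq_limit} we can choose $\eta'\leq\min(\eps,\eta/3)$ such that, for $f$ near $\phi^1$, we have $|Q^{\pm1}_{p,x,y}(0)|\leq\eta/3$ whenever $x\in\cW^s_{\eta'}(p)$ and $y\in\cW^u_{\eta'}(p)$. Take $r$ as in \eqref{eq_leafwise}, and then $\kappa$ as in Lemma \ref{lem_access}(1). Given $p$, let $x,y$ be the points provided by that lemma. By Lemma \ref{lem_invariance},
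\[
h_*\big(Q^{\pm1}_{p,x,y}(0)\big)=Q^{\pm1}_{hp,hx,hy}(0).
\]
Since $h_*$ is monotone, it maps $[-\kappa,\kappa]\subset L_p$ into $[-\eta/3,\eta/3]$. Together with \eqref{eq_leafwise} and the local product structure, this proves the lemma with $\delta=\min(r,\kappa)/K$.
\end{proof}

\begin{theorem}\label{thm_nondegenerate}
If $\phi^t$ is nondegenerate, then every $f$ near $\phi^1$ satisfies the dichotomy.
\end{theorem}

\begin{proof}
By Lemma \ref{lem_access}, $f$ is accessible. So by Theorem \ref{thm_center} it is enough to show that $\cZ^c(f)$ has finite index in $\cZ(f)$.

Apply Lemma \ref{lem_equicontinuous} with $\eta=\eta_0/3$. Choose a finite $\delta$-dense set $F\subset M$, and a finite partition $\mathcal P$ of $M$ into sets of diameter at most $\eta$. Each coset $\cZ^c(f)g$ contains an element $h$ as in that lemma, and $h$ induces a map $F\to\mathcal P$. If $h$ and $h'$ induce the same map, then $d(hx,h'x)\leq3\eta$ for all $x$. By Lemma \ref{lem_expansive}, $h'h^{-1}\in\cZ^c(f)$. So the index is at most $|\mathcal P|^{|F|}$.
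\end{proof}

We now produce nondegenerate flows by time changes. Let $X$ be the generator of $\phi^t$. For a smooth positive function $u$, let $\phi_u^t$ be the flow of $X/u$, which is again Anosov. The proof below is a dimension count: $k$ points of $A$ and $k$ points of $B$ depend on $O(k)$ parameters, but they must satisfy $k^2$ equations.

\begin{lemma}\label{lem_dense}
For every Anosov flow $\phi^t$, the flow $\phi^t_u$ is nondegenerate for a residual set of positive functions $u\in C^\infty(M)$.
\end{lemma}

\begin{proof}
All leaves and quadrilaterals are those of $\phi^t$, unless we say otherwise. For $x\in\cW^s(p)$ and $y\in\cW^u(p)$, let $x'$ and $y'$ be the images of $x$ and $y$ under the flow $\phi_u$ at the respective times
\[
\int_0^\infty\big(u(\phi^tx)-u(\phi^tp)\big)\,dt\qquad\text{and}\qquad-\int_{-\infty}^0\big(u(\phi^ty)-u(\phi^tp)\big)\,dt .
\]
The maps $x\mapsto x'$ and $y\mapsto y'$ are homeomorphisms onto the strong leaves of $\phi^t_u$ through $p$. Following the four strong legs of a small quadrilateral, we find that $\Delta_{\phi_u}(p,x',y')=D_u(p,x,y)$, where
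\begin{align*}
D_u(p,x,y)={}&\int_{-\infty}^0\big(u(\phi^tz)-u(\phi^tx)-u(\phi^ty)+u(\phi^tp)\big)\,dt+\int_0^{\Delta}u(\phi^tz)\,dt\\
&+\int_0^\infty\big(u(\phi^tw)-u(\phi^ty)-u(\phi^tx)+u(\phi^tp)\big)\,dt .
\end{align*}
This expression makes sense for all $u\in C^\infty(M)$. It is linear in $u$ and jointly continuous. It is also H\"older in $(p,x,y)$, with an exponent $\gamma>0$ that depends only on $\phi^t$. Indeed, $z$, $w$ and $\Delta$ are H\"older functions of $(p,x,y)$, because the strong foliations are H\"older. The part of the integrals over $|t|\geq T$ is exponentially small in $T$, and the rest has a Lipschitz constant at most exponential in $T$. It remains to take $T$ equal to a small multiple of the absolute value of the logarithm of the distance between two triples.

Choose $k$ with $k^2>(2k+1)\dim M/\gamma$. Let $\Omega\subset M^{2k+1}$ be the compact set of configurations $\omega=(p,x_1,\dots,x_k,y_1,\dots,y_k)$ with $x_i\in\cW^s_\eps(p)$ and $y_j\in\cW^u_\eps(p)$. Define linear maps
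\[
P_\omega\colon C^\infty(M)\to\R^{k^2},\qquad P_\omega(u)=\big(D_u(p,x_i,y_j)\big)_{1\leq i,j\leq k},
\]
and let $\Omega'\subset\Omega$ be the open subset where $P_\omega$ is onto.

\emph{Step 1: for a residual set of $u$, we have $P_\omega(u)\neq0$ for all $\omega\in\Omega'$.} Cover $\Omega'$ by countably many compact sets $\Omega_i$, each with a $k^2$-dimensional subspace $V_i\subset C^\infty(M)$ on which $P_\omega$ is invertible for all $\omega\in\Omega_i$. Consider the set of $u$ such that $P_\omega(u)=0$ for some $\omega\in\Omega_i$. It is closed. Its intersection with any affine space $u_0+V_i$ is the image of $\Omega_i$ under the $\gamma$-H\"older map
\[
\omega\mapsto u_0-(P_\omega|_{V_i})^{-1}P_\omega(u_0).
\]
This image has Hausdorff dimension at most $(2k+1)\dim M/\gamma<k^2$. So the set has empty interior, and Step 1 follows.

\emph{Step 2: if $p$ is not periodic, and $A\subset\cW^s_\eps(p)$, $B\subset\cW^u_\eps(p)$ are nontrivial continua containing $p$, then $\{p\}\times A^k\times B^k$ meets $\Omega'$.} For small $r>0$ and $0\leq i,j\leq k$, choose $x_i\in A$ and $y_j\in B$ at leafwise distances $ir$ and $jr$ from $p$. Let $z_{ij}$ be the corner $z$ of the quadrilateral of $(p,x_i,y_j)$. Thus $z_{i0}=x_i$, $z_{0j}=y_j$ and $z_{00}=p$.

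Take flow box coordinates $(\xi,t)$ centered at $p$, in which $X=\partial_t$. The bundles $E^s$ and $E^u$ are continuous, so
\[
\xi(z_{ij})=\xi(x_i)+\xi(y_j)+o(r).
\]
Also, the vectors $\xi(x_i)$ and $\xi(y_j)$ lie within $o(r)$ of the complementary subspaces $D\xi(E^s(p))$ and $D\xi(E^u(p))$. Hence the $(k+1)^2$ points $\xi(z_{ij})$ are at mutual distances at least $c_0r$, with $c_0>0$ independent of $r$. For $1\leq l,m\leq k$ put
\[
u_{lm}(\xi,t)=\chi(t)\,\zeta\Big(\frac{\xi-\xi(z_{lm})}{c_0r}\Big).
\]
Here $\chi$ is a fixed bump function with integral $1$, supported in the time interval of the box. The function $\zeta$ is a fixed bump function supported in the open unit ball, with $\zeta(0)=1$.

Fix a large $T$. Since $p$ is not periodic, for small $r$ the orbit segments $\phi^{[-T-1,T+1]}(z_{ij})$ meet the supports of these functions only during their passage through the box around time $0$. So for $i,j\geq1$, the part of $D_{u_{lm}}(p,x_i,y_j)$ coming from $|t|\leq T$ equals $1$ if $(i,j)=(l,m)$, and $0$ otherwise.

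For $|t|\geq T$, each integrand is a sum of two differences of values of $u_{lm}$, at points at distance $O(r\lambda^{|t|})$. The Lipschitz constant of $u_{lm}$ is $O(1/r)$. So this part contributes $O(\lambda^T)$, with a constant independent of $r$ and $T$. Taking $T$ large and then $r$ small, the $k^2\times k^2$ matrix $\big(D_{u_{lm}}(p,x_i,y_j)\big)$ is close to the identity. Hence $P_\omega$ is onto.

\emph{Step 3: conclusion.} Let $u>0$ be as in Step 1, and suppose that $\phi^t_u$ is degenerate. Let $(p,A',B')$ be the corresponding data for $\phi_u^t$, with $A'$ and $B'$ very small. We may assume that $p$ is not periodic. Indeed, degeneracy means that, for the flow $\phi^t_u$, the local strong unstable leaf of each point of $A'$ meets the local strong stable leaf of each point of $B'$. If $p$ is periodic, choose $q\in A'\setminus\{p\}$. This point is not periodic. Slide $B'$ along local strong stable leaves into the strong unstable leaf of $q$. The same intersection property then holds with base point $q$.

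Let $A$ and $B$ be the preimages of $A'$ and $B'$ under $x\mapsto x'$ and $y\mapsto y'$. Then $D_u(p,\cdot,\cdot)$ vanishes on $A\times B$. By Step 2, $P_\omega(u)=0$ for some $\omega\in\Omega'$. This contradicts the choice of $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_generic}]
Consider the set of Anosov vector fields for which the dichotomy holds on a $C^1$-neighborhood of the time-one map. It is $C^1$-open, since the time-one map depends continuously on the vector field. It is $C^\infty$-dense by Theorem \ref{thm_nondegenerate} and Lemma \ref{lem_dense}.

Now suppose that $X$ preserves a smooth volume $\mathrm{Vol}$ of total mass $1$. Choose $u$ close to $1$ with $\phi^t_u$ nondegenerate, and multiply it by a constant so that $\int u\,d\mathrm{Vol}=1$. The field $X/u$ preserves $u\,\mathrm{Vol}$. By Moser's theorem, some diffeomorphism $C^\infty$-close to the identity sends $u\,\mathrm{Vol}$ to $\mathrm{Vol}$. It sends $X/u$ to a vector field close to $X$ whose flow is nondegenerate and preserves $\mathrm{Vol}$.
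\end{proof}

\section{Proofs of Theorems \ref{thm_geodesic} and \ref{thm_example}}

For geodesic flows we do not use nondegeneracy. Instead we apply the bound \eqref{eq_length} to closed center leaves, as in \cite{BG,DWX}. The finiteness of the index is essentially contained in \cite{DWX}, and we include a short proof. What was missing for Theorem \ref{thm_geodesic} is Theorem \ref{thm_center}.

\begin{proof}[Proof of Theorem \ref{thm_geodesic}]
Let $M=T^1V$ with $V$ negatively curved, and let $\Gamma=\pi_1(V)$. After replacing $f$ by its inverse if needed, and rescaling time, we may assume that $t_0=1$. The flow is contact, so $\phi^1$ is accessible \cite{KK}. Accessibility is $C^1$-open when the center is one-dimensional \cite{Did}. So by Theorem \ref{thm_center} it is enough to show that $\cZ^c(f)$ has finite index in $\cZ(f)$.

The kernel of $\pi_1(M)\to\Gamma$ is trivial or cyclic, and $\Gamma$ has no nontrivial abelian normal subgroup. So this kernel is characteristic. Hence each $g\in\cZ(f)$ lifts to a diffeomorphism $\wt g$ of $T^1\wt V$, and $\wt g\gamma=\Theta(\gamma)\wt g$ for an automorphism $\Theta$ of $\Gamma$. This defines a homomorphism $\cZ(f)\to\mathrm{Out}(\Gamma)$. We show that its image is finite and that its kernel lies in $\cZ^c(f)$.

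The orbit equivalence between $c^t$ and $\phi^t$ identifies the lifted center leaves with the oriented geodesics of $\wt V$. Each $\gamma\neq1$ translates exactly one lifted leaf in the positive direction, by a length $\ell_c(\gamma)$. This length is comparable, up to a uniform factor, to the translation length $\ell(\gamma)$ in $\wt V$. The map $\wt g$ sends the leaf of $\gamma$ to the leaf of $\Theta(\gamma)$, and a fundamental segment to a fundamental segment. So \eqref{eq_length} gives
\[
\ell(\Theta(\gamma))\leq C(\ell(\gamma)+1),
\]
with $C$ independent of $g$ and $\gamma$.

Breuillard and Fujiwara \cite{BF} proved that every finite set $S$ of isometries of a Gromov hyperbolic geodesic space satisfies
\[
\inf_{o}\max_{s\in S}d(o,so)\leq\max_{s\in S\cup S^2}\ell(s)+C',
\]
where $C'$ depends only on the hyperbolicity constant. Apply this to the image under $\Theta$ of a fixed finite generating set of $\Gamma$. We find a point $o\in\wt V$ that is moved a uniformly bounded distance by the images of all the generators. After composing $\Theta$ with an inner automorphism, we may take $o$ in a fixed compact fundamental domain. This leaves finitely many possibilities for $\Theta$. So the image is finite.

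If $g$ is in the kernel, then some lift $\wt g$ commutes with $\Gamma$, and so it is at bounded distance from the identity. It also preserves the orientation of center leaves. Hence it preserves both endpoints at infinity of each lifted leaf, and therefore fixes each leaf. The lift of $c^t$ to $T^1\wt V$ is a free and proper flow. So $\wt g(x)=c^{\sigma(x)}(x)$ with $\sigma$ continuous and $\Gamma$-invariant, and $g\in\cZ^c(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_example}]
Let $A\in\mathrm{SL}(2,\Z)$ be hyperbolic, and let $M_0$ be its mapping torus. By Lemma \ref{lem_dense}, the suspension flow has a nondegenerate time change $\phi^t_0$. This flow preserves a smooth volume. We rescale it so that the closed orbit through the origin $p_0$ has period $1$.

Let $B=A\otimes I_m$, acting on $\T^{2m}$, and let $M$ be the mapping torus of $A\times B$. The projection $\pi\colon M\to M_0$ is a flat $\T^{2m}$-bundle. The group
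\[
G=\{A^j\otimes E\mid j\in\Z,\ E\in\mathrm{SL}(m,\Z)\}\cong\Z\times\mathrm{SL}(m,\Z)
\]
commutes with $B$, so it acts faithfully on $M$, preserving each fiber. The horizontal lift of any vector field on $M_0$ is $G$-invariant. If the field preserves the volume of $M_0$, then its lift preserves the product of this volume with the Haar measure of the fibers.

Let $\phi^t$ be the horizontal lift of $\phi^t_0$. It is a time change of the suspension of $A\times B$, so it is a volume-preserving Anosov flow. The map $\pi$ intertwines the two flows and restricts to a submersion between their strong leaves. Hence $\Delta_\phi(p,x,y)=\Delta_{\phi_0}(\pi p,\pi x,\pi y)$ for small quadrilaterals, and $\phi^t$ satisfies the hypothesis of Lemma \ref{lem_access}. So every $f$ near $\phi^1$ is accessible. In particular $\phi^t$ is not a constant roof suspension, and it is mixing by Anosov's alternative.

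Choose a divergence-free vector field $Y$ on $M_0$ such that $Y(p_0)=0$ and $DY(p_0)=\mathrm{diag}(0,1,-1)$ in the splitting $E^s\oplus E^c\oplus E^u$. Let $f_s$ be the composition of $\phi^1$ with the time-$s$ map of the horizontal lift of $Y$. Then $f_s$ preserves volume, commutes with $G$, and tends to $\phi^1$ in the $C^\infty$ topology as $s\to0$.

For small $s\neq0$, the origin of the fiber over $p_0$ is a hyperbolic fixed point of $f_s$, with center eigenvalue $e^s$. The time-one map of an Anosov flow has no isolated fixed point. So $\cZ(f_s)$ is discrete by Theorem \ref{thm_center}, and $f_s$ embeds in no flow. Finally, $G$ acts trivially on $M_0$, while no nonzero power of $f_s$ does. Therefore $\cZ(f_s)$ contains $\langle f_s\rangle\times G\cong\Z^2\times\mathrm{SL}(m,\Z)$.
\end{proof}

\end{document}
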